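\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Per}{\mathscr P}
\newcommand{\tb}{\widetilde\beta}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\supp}{supp}

\title[Power growth of toric periods]{Power growth of toric periods and resonance for reductive subgroups}
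\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F70, 11F72}

\begin{document}

\begin{abstract}
We prove that periods of Hecke-Maass forms along compact maximal flats can exceed their quadratic mean by a power of the eigenvalue. This happens for CM tori in inner forms of $\mathbf{PGL}_n$ over an imaginary quadratic field when $n\geq3$, for suitable tori in $\Q$-forms of $\mathbf{PGL}_{2m}$ when $m\geq2$, and for all compact maximal flats attached to a class of odd orthogonal groups. The proof correlates the toric period with a second period that is supported on a sparse family of functorial lifts. We also prove omega results for periods along general reductive subgroups, with three growth rates determined by a single invariant.
\end{abstract}

\maketitle

\section{Introduction}

We show that toric periods of Hecke-Maass forms can grow like a power of the eigenvalue, already for groups of type $A_2$. The simplest form of the result is the following.

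\begin{theorem}\label{simplified}
Let $F$ be an imaginary quadratic field and $D$ a central division algebra of degree $n\geq3$ over $F$ that admits an involution of the second kind. Let $\bG=\Res_{F/\Q}\mathbf{PGL}_1(D)$, which has $\R$-rank $r=n-1$. Let $X$ be an associated adelic locally symmetric space and $(f_j)$ an orthonormal basis of Hecke-Maass forms on $X$, with Laplacian eigenvalues $\lambda_j$. Let $\bH\subset\bG$ be the maximal torus defined by a maximal subfield of $D$ that is a CM field. Then
\[ \max_{\lambda_j\leq x}\lambda_j^{r/4}\,|\Per_\bH(f_j)|\gg x^{(n-1)(n-2)/8} \qquad (x\to\infty). \]
\end{theorem}

Every such $D$ contains infinitely many maximal subfields that are CM. The full statement is Theorem~\ref{complex}, and two features of it should be pointed out now. First, the growth is not caused by the normalization. The large periods occur at tempered spectral parameters in every open cone, and they exceed the quadratic mean over a bounded spectral window by the same power.

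Second, the only lower bound beyond $\mathbf{GL}_2$ that we know of for such periods is due to Michels \cite{Mic2}. It is a power of $\log\log x$, for $\Q$-forms of $\mathbf{PGL}_3$. On the basis of an expected relation with $L(1,\pi)L(1,\widetilde\pi)$, Michels suggests that a power of $\log\log x$ is the true order of growth. The case $n=3$ of Theorem~\ref{simplified} shows that over an imaginary quadratic field the growth is at least $x^{1/4}$.

\subsection{The spectral growth of periods}

Let $\bG$ be a connected anisotropic semisimple $\Q$-group and $\bH$ a connected reductive subgroup. A suitable orbit of $\bH$ projects to a totally geodesic cycle in $X$, say of dimension $d$. By a theorem of Zelditch \cite{Zel}, the periods along it have quadratic mean of order $\lambda^{-d/4}$. The question put forward in \cite[\S1.1]{Mic2} is how far individual periods can exceed this mean.

There are two established methods. The \emph{resonance} or amplification method weights the periods by Hecke eigenvalues. It was introduced for this purpose by Iwaniec and Sarnak \cite{IS}, and runs parallel to Soundararajan's method for $L$-functions \cite{Sou}. On arithmetic surfaces it gives growth $\exp(c\sqrt{\log\lambda/\log\log\lambda})$ at CM points \cite{Mil1} and along closed geodesics \cite{Mic1}. It gives power growth at points with a large stabilizer \cite{Mil2,BM1}. The \emph{distinction} method of Rudnick and Sarnak \cite{RS} shows that the period vanishes outside a sparse family of lifts, which must then carry the whole mean square. It has produced large point values on several families of spaces \cite{Do2,LO,BM2}.

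A maximal torus seems too small for either method to give power growth. Michels accordingly places toric periods beyond $\mathbf{GL}_2$ in a ``gray zone'', and expects that resonance gives no growth at all for $\mathbf{PGL}_n$ with $n\geq4$ \cite[\S1.4]{Mic2}.

As observed in \cite[\S1.3]{Mic2}, the factor $\lambda^{d/4}$ may be the wrong normalization near special spectral parameters. We therefore compare each period with its actual spectral neighbors. Let $\nu_j\in\fa^*_\C$ be the spectral parameter of $f_j$, and $\tb$ the usual majorant of the Plancherel density; see \S\ref{prelim} for all notation. Fix any $C\geq1$, and define the local mean square and the relative size of a period by
\begin{equation}\label{defM}
\begin{split}
\mathcal M_\bH(\mu)&=(1+|\mu|)^{-d}+\frac1{\tb(\mu)}\sum_{|\re\nu_j-\mu|\leq C}|\Per_\bH(f_j)|^2,\\
\mathcal R_\bH(f_j)&=\frac{|\Per_\bH(f_j)|^2}{\mathcal M_\bH(\re\nu_j)}.
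\end{split}
\end{equation}
The first term of $\mathcal M_\bH$ ensures that $\mathcal R_\bH(f_j)\ll(1+\lambda_j)^{d/2}|\Per_\bH(f_j)|^2$. A lower bound for $\mathcal R_\bH$ thus implies the same bound in the classical normalization.

\subsection{Power growth of toric periods}

The main result is the following.

\begin{theorem}\label{complex}
Let $\bG$, $\bH$ and $(f_j)$ be as in Theorem~\ref{simplified}, and let $\Omega\subset\fa^*$ be open and nonempty. For all sufficiently large $t$ there exists $j$ with $\nu_j\in t\Omega$ and
\[ t^r|\Per_\bH(f_j)|^2\gg\mathcal R_\bH(f_j)\gg t^{(n-1)(n-2)/2}. \]
\end{theorem}

For $n\geq5$ the periods are therefore unbounded even without normalization. Power growth also occurs for $\Q$-forms of $\mathbf{PGL}_n$ in every even degree $n\geq4$.

\begin{theorem}\label{real}
Let $D$ be a central division algebra of degree $n=2m\geq4$ over $\Q$, split over $\R$. Let $\bG=\mathbf{PGL}_1(D)$ and $r=n-1$, and let $(f_j)$ be an orthonormal basis of Hecke-Maass forms on an associated locally symmetric space. Let $\bH$ be the torus defined by a totally real maximal subfield of $D$ that contains a quadratic field. Let $\Omega\subset\fa^*$ be an open set containing a regular point of the form $(x_1,\ldots,x_m,-x_m,\ldots,-x_1)$. For all sufficiently large $t$ there exists $j$ with $\nu_j\in t\Omega$ and
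\[ t^r|\Per_\bH(f_j)|^2\gg t^{m-1}. \]
For this $j$ we have $\mathcal R_\bH(f_j)\gg t^{m-1}$ if $m\geq3$, and $\mathcal R_\bH(f_j)\gg t/(\log t)^3$ if $m=2$.
\end{theorem}

For odd orthogonal groups no arithmetic condition on the torus is needed.

\begin{theorem}\label{orthogonal}
Let $F\neq\Q$ be a totally real field. Let $V$ be a quadratic space of odd dimension over $F$, of signature $(s,r)$ with $s>r\geq2$ at one real place and positive definite at the others. Let $X$ be a locally symmetric space associated to $\bG=\Res_{F/\Q}\mathbf{SO}(V)$, and let $\bH\subset\bG$ be any maximal torus of $\R$-rank $r$. For all sufficiently large $t$ there is an $L^2$-normalized Hecke-Maass form $f$ on $X$ with eigenvalue $\lambda\asymp t^2$ and
\[ \lambda^{r/4}|\Per_\bH(f)|\gg\lambda^{(r-1)/2}. \]
\end{theorem}

In this last theorem we omit the Hecke operators at a finite set of primes that depends on $\bH$, and we claim the bound only in the classical normalization.

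\subsection{Spectral resonance for general subgroups}

We also carry out the resonance method for a general pair $(\bG,\bH)$. When $\chi$ is a cocharacter of $\bH_{\overline\Q}$, let $\|\chi\|_\bG$ and $\|\chi\|_\bH$ be half the sum of its positive weights on the Lie algebras of $\bG$ and $\bH$ respectively. Define
\[ \sigma(\bG,\bH)=\inf_{\chi\neq1}\bigl(\|\chi\|_\bG-2\|\chi\|_\bH\bigr)\in\tfrac12\mathbb Z\cup\{\pm\infty\}. \]

\begin{theorem}\label{resonance}
Assume that every $\Q$-simple factor of $\bG$ is noncompact over $\R$ and is not contained in $\bH$. There exists $c>0$ such that, as $x\to\infty$,
\[ \max_{\lambda_j\leq x}\mathcal R_\bH(f_j)\gg
\begin{cases}
x^c&\text{if }\sigma(\bG,\bH)\leq0,\\
\exp\bigl(c\sqrt{\log x/\log\log x}\bigr)&\text{if }\sigma(\bG,\bH)=\frac12,\\
(\log\log x)^c&\text{if }\sigma(\bG,\bH)=1.
\end{cases} \]
\end{theorem}

The condition $\sigma\leq0$ is the largeness condition of Brumley and Marshall \cite{BM1}, who proved power growth when $\bH(\R)$ is a maximal compact subgroup. A maximal torus in a form of $\mathbf{PGL}_n$ has $\sigma=(n-1)/2$. The other two cases therefore contain the growth rates of \cite{Mil1,Mic1,Mic2} for compact quotients, though without their explicit constants and short spectral windows. New examples include anisotropic forms of the Gross-Prasad pairs $\mathbf{SO}_n\subset\mathbf{SO}_n\times\mathbf{SO}_{n+1}$, which have $\sigma=\frac12$, and of $\mathbf{SO}_n\subset\mathbf{SL}_n$, which have $\sigma=1$.

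The last two rates are those that resonance gives for an $L$-function at the point $s=\sigma$. Theorems~\ref{complex}--\ref{orthogonal} show that this analogy does not govern the maximal growth, since power growth occurs for pairs with arbitrarily large $\sigma$.

\subsection{A mixed mean value}

The idea behind Theorems~\ref{complex}--\ref{orthogonal} is to apply distinction to a different subgroup $\bL$, and to use its period as a resonator for the period of $\bH$. Call a connected reductive subgroup \emph{adapted} if its real points are stable under the Cartan involution. Its orbit through the base point of the symmetric space then has a tangent space $\fp_\bH\subset\fp$, of dimension $d_\bH$. Let $N=\dim\fp$.

\begin{theorem}\label{transfer}
Let $\bH,\bL\subset\bG$ be adapted, and assume that one of $\fp_\bH$, $\fp_\bL$ contains the other. Put $e=N-\max(d_\bH,d_\bL)$. Let $\Omega\subset\fa^*\cong\fa$ be a bounded open set that contains a $K_\infty$-conjugate of a vector orthogonal to $\fp_\bH+\fp_\bL$. Then, for all sufficiently large $t$,
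\[ \sum_{\substack{\re\nu_j\in t\Omega\\ \Per_\bL(f_j)\neq0}}|\Per_\bH(f_j)|^2\gg t^{2e-(N-d_\bL)}. \]
\end{theorem}

The proof evaluates the correlation of the two periods. For the Laplacian alone, such correlations appear in \cite{Zel}; we prove a version for the joint spectrum. It then remains to count the forms with $\Per_\bL\neq0$, as in \cite{RS}.

The picture behind Theorem~\ref{complex} is the following. Here $\bL$ is a definite unitary group, which fixes a point of the flat. The distinguished forms are base changes from $\Q$, and as in \cite{LO} they have peaks of height about $t^{n(n-1)/4}$ at that point. A peak has width $1/t$, so it contributes $t^{n(n-1)/4-r}$ to the toric period, whose typical size is $t^{-r/2}$. The two sizes agree for $n=2$, as Waldspurger's formula and the Lindel\"of hypothesis require. For $n\geq3$ the peak is larger.

We do not determine the exact maximal growth in any of these cases. In particular, the prediction of \cite{Mic2} for $\Q$-forms of $\mathbf{PGL}_3$ remains open, because those groups have no subgroup that could serve as $\bL$.

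Theorem~\ref{transfer} is proved in \S\ref{means}, the counting is done in \S\ref{counting}, and Theorems~\ref{simplified}--\ref{orthogonal} are deduced in \S\ref{extreme}. Theorem~\ref{resonance} is proved in \S\ref{comparison} and \S\ref{amplifiers}.

\section{Preliminaries}\label{prelim}

Throughout, $\bG$ is a connected anisotropic semisimple $\Q$-group for which $G=\bG(\R)$ is noncompact. Implied constants may depend on the groups, the level, $C$ and $\Omega$.

\subsection{Lie groups and spherical functions}

Let $\theta$ be a Cartan involution of $G$ with fixed group $K_\infty$, and let $\fg=\mathfrak k\oplus\fp$ be the Cartan decomposition. The symmetric space $S=G/K_\infty$ has base point $o$ and dimension $N$, and carries the metric given by the Killing form. Let $\fa\subset\fp$ be maximal abelian, of dimension $r$, and identify it with $\fa^*$. Let $W$ be the Weyl group, $m_\alpha$ the multiplicity of a restricted root $\alpha$, and $\rho$ the half-sum of the positive roots. The Haar measure on $G$ is the one that pushes forward to the Riemannian measure on $S$.

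Let $a:G\to\fa$ be the Iwasawa projection and $E:\fp\to\fa$ the orthogonal projection. The spherical functions are
\[ \varphi_\nu(g)=\int_{K_\infty}e^{(\rho+i\nu)(a(kg))}\,dk. \]
For $k\in K_\infty$ and bounded $Z\in\fp$ we have
\begin{equation}\label{iwasawa}
|a(k\exp Z)|\leq|Z|,\qquad a(k\exp Z)=E(\Ad_kZ)+O(|Z|^2),
\end{equation}
and the first bound holds in each simple factor separately.

For $k\in C_c^\infty(K_\infty\backslash G/K_\infty)$ put $\widehat k(\nu)=\int_Gk\varphi_\nu$, and write $k(go,g'o)=k(g^{-1}g')$. We use the following facts from \cite[Chapter IV]{Hel}. By the Paley-Wiener theorem, the transforms of the functions $k$ supported in the ball of radius $R$ are exactly the Fourier transforms of the smooth $W$-invariant functions on $\fa$ supported in the ball of radius $R$. The inversion formula is
\begin{equation}\label{inversion}
k(g)=\int_{\fa^*}\widehat k(\nu)\varphi_{-\nu}(g)\beta(\nu)\,d\nu .
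\end{equation}
The Gindikin-Karpelevich formula gives
\begin{equation}\label{plancherel}
\beta(\nu)\ll\tb(\nu):=\prod_{\alpha>0}(1+|\langle\alpha,\nu\rangle|)^{m_\alpha},\qquad
\lim_{t\to\infty}\frac{\beta(t\nu)}{t^{N-r}}=c\prod_{\alpha>0}|\langle\alpha,\nu\rangle|^{m_\alpha},
\end{equation}
with $c>0$.

We need two decay estimates, for real $\nu$ and bounded $Z\in\fa$. If $\fs$ is a noncompact simple ideal of $\fg$ and a subscript denotes projection to $\fs$, then by \cite[Theorem 2]{BP}
\begin{equation}\label{BPbound}
\varphi_\nu(\exp Z)\ll(1+|\nu_\fs||Z_\fs|)^{-1/2}.
\end{equation}
If $\nu$ lies in a compact set of regular elements and $t\geq1$, then by \cite[Theorem 1.3]{Mar}
\begin{equation}\label{Marbound}
\varphi_{t\nu}(\exp Z)\ll\prod_{\alpha>0}(1+t|\alpha(Z)|)^{-m_\alpha/2}.
\end{equation}

\subsection{Hecke-Maass forms}

Let $K_f=\prod_pK_p\subset\bG(\A_f)$ be compact open, and give each $K_p$ volume $1$. Put $[\bG]=\bG(\Q)\backslash\bG(\A)$ and $X=[\bG]/K_\infty K_f$. Both are compact. Fix a finite set of bad primes outside which $K_p$ is hyperspecial, and let $\mathcal H$ be the spherical Hecke algebra at the other primes. We regard its elements as bi-$K_f$-invariant functions on $\bG(\A_f)$. Similarly, we extend $k\in C_c^\infty(K_\infty\backslash G/K_\infty)$ to $\bG(\A)$ as $k\otimes1_{K_f}$.

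A Hecke-Maass form is a joint eigenfunction on $X$ of $\mathcal H$ and of the invariant differential operators on $S$. Let $(f_j)$ be an orthonormal basis of such forms. An element $\omega\in\mathcal H$ acts on $f_j$ by a scalar $\widehat\omega(f_j)$, and $k$ acts by $\widehat k(\nu_j)$. The parameter $\nu_j$ is defined up to $W$, and conditions on it are understood to hold for some $W$-conjugate. Unitarity gives $|\varphi_{\nu_j}|\leq1$, $|\im\nu_j|\leq|\rho|$ and $\overline\nu_j\in W\nu_j$. In particular, $\nu_j$ is real when $\re\nu_j$ is regular. We have $\lambda_j=|\re\nu_j|^2+O(1)$.

\subsection{Periods}\label{periods}

Every connected reductive subgroup $\bH\subset\bG$ is adapted for some choice of $\theta$ \cite{Mos}, and we always assume that such a choice has been made. Then $Y_\bH=\bH(\R)o=\exp(\fp_\bH)o$ is totally geodesic. We normalize the Haar measure on $\bH(\R)$ so that it pushes forward to the Riemannian measure on $Y_\bH$, and give each $K_p\cap\bH(\Q_p)$ volume $1$. The quotient $[\bH]$ is compact, and we set
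\[ \Per_\bH(f)=\int_{[\bH]}f(h)\,dh. \]
When $\bH$ is a maximal torus of maximal $\R$-rank, being adapted means that $o$ lies on the flat of $\bH$. Two such base points differ by an element of $\bH(\R)$. The periods are then independent of the choice, and they are the periods considered in \cite{Mic2}.

Integrating the pre-trace formula over $[\bH]$ in one variable gives
\begin{equation}\label{spectral}
\mathcal K_\bH[k](x):=\int_{[\bH]}\sum_{\gamma\in\bG(\Q)}k(x^{-1}\gamma h)\,dh=\sum_j\widehat k(\nu_j)\overline{\Per_\bH(f_j)}f_j(x),
\end{equation}
with uniform convergence. Unfolding gives
\begin{equation}\label{geometric}
\mathcal K_\bH[k](x)=\sum_{\gamma\in\bG(\Q)/\bH(\Q)}\epsilon(x,\gamma)\int_{\gamma Y_\bH}k(x_\infty o,y)\,dy,
\end{equation}
where $\epsilon(x,\gamma)$ is $1$ if $x_f\in\gamma\bH(\A_f)K_f$ and $0$ otherwise. Suppose that $x$ lies in a fixed compact set and that $k$ is supported in the unit ball. Because $[\bH]$ is compact, the cosets that contribute to \eqref{geometric} then belong to a fixed finite set.

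\subsection{Test functions}

The following construction is standard; compare \cite[\S3.2]{Mic2}.

\begin{lemma}\label{window}
For $\mu\in\fa^*$ there is a function $k'_\mu\in C_c^\infty(K_\infty\backslash G/K_\infty)$, supported in the ball of radius $\frac12$, such that $k_\mu=k'_\mu*(k'_\mu)^*$ has the following properties.
\begin{enumerate}
\item $\widehat k_\mu(\nu_j)\geq0$ for all $j$, and $\widehat k_\mu(\nu_j)\geq1$ if $|\re\nu_j-\mu|\leq C$.
\item $\widehat k_\mu(\nu)\ll_A\sum_{w\in W}(1+|w\nu-\mu|)^{-A}$ for real $\nu$, uniformly in $\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi$ be the Fourier transform of a function in $C_c^\infty(\fa)$, with $\psi\geq0$ on $\fa^*$ and $\psi(0)=2$. Define $k'_\mu$ by $\widehat{k'_\mu}(\nu)=\sum_w\psi(\varepsilon(w\nu-\mu))$. When $|\im\nu|\leq|\rho|$, every term has real part at least $-O(\varepsilon)$. When moreover $|\re\nu-\mu|\leq C$, one term is $2+O(\varepsilon)$. It suffices to take $\varepsilon$ small.
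\end{proof}

\section{Mean values of periods}\label{means}

In this section we prove Theorem~\ref{transfer}, together with the upper bounds for mean squares that are used later.

\subsection{An upper bound}

\begin{lemma}\label{upper}
Let $\bH$ be adapted and $d=d_\bH$. For $t\geq1$ we have
\[ \sum_{|\re\nu_j|\leq t}|\Per_\bH(f_j)|^2\ll t^{N-d}. \]
Let $\fg'$ be an ideal of $\fg$ with $\fp\cap\fg'\not\subset\fp_\bH$, and denote projection to $\fg'$ by a prime. For $1\leq u\leq t$, the terms with $|\re\nu_j'|\leq u$ contribute $O(ut^{N-d-1})$.
\end{lemma}

\begin{proof}
For the first statement take $\fg'=0$ and $u=t$ in what follows. Put $N'=\dim(\fp\cap\fg')$ and $d'=\dim(\fp_\bH\cap\fg')$. Choose $k\geq0$ of integral $1$ and of size $O(u^{N'}t^{N-N'})$, such that $k(\exp Z)$ is supported on
\[ |Z'|\leq\varepsilon/u,\qquad|Z-Z'|\leq\varepsilon/t. \]
If $\varepsilon$ is a small constant, \eqref{iwasawa} shows that $|\widehat k(\nu_j)|\geq\frac12$ for the indices in question.

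Consider the set of $y\in\gamma Y_\bH$ with $k(x_\infty o,y)\neq0$. If it is nonempty, move one of its points to $o$ by an element of $\bH(\R)\gamma^{-1}$. The set is then contained in the image under $\exp$ of
\[ \{Z\in\fp_\bH:|Z'|\leq2\varepsilon/u,\ |Z-Z'|\leq2\varepsilon/t\}, \]
which has volume $O(u^{-d'}t^{d'-d})$. By \eqref{geometric},
\[ 0\leq\mathcal K_\bH[k]\ll t^{N-d}(u/t)^{N'-d'}. \]
The integral of $\mathcal K_\bH[k]$ over $[\bG]$ equals $\Vol([\bH])$, so $\|\mathcal K_\bH[k]\|_2^2$ satisfies the same bound. Now apply Parseval's identity to \eqref{spectral}, noting that $N'-d'\geq1$ in the second statement.
\end{proof}

\subsection{The Euclidean limit}

\begin{lemma}\label{kernel}
Let $h\in C_c^\infty(\fp)$ be $K_\infty$-invariant. For $t\geq1$ there are functions $k_t\in C_c^\infty(K_\infty\backslash G/K_\infty)$, supported in the unit ball, with the following properties.
\begin{enumerate}
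\item $\widehat k_t(\nu)\ll_A\bigl(1+\operatorname{dist}(\re\nu,\,t\supp h|_\fa)\bigr)^{-A}$ for $|\im\nu|\leq|\rho|$.
\item $t^{-N}k_t(\exp(Z/t))\ll_A(1+|Z|)^{-A}$ for $Z\in\fp$.
\item There is a constant $c>0$ such that for every $Z\in\fp$,
\[ \lim_{t\to\infty}t^{-N}k_t(\exp(Z/t))=c\int_\fp h(\xi)e^{-i\langle\xi,Z\rangle}\,d\xi. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $h(\nu)=\int_\fa\check h(Z)e^{i\nu(Z)}dZ$ for $\nu\in\fa$, where $\check h$ is a $W$-invariant Schwartz function. Let $b\in C_c^\infty(\fa)$ be $W$-invariant, supported in the unit ball and equal to $1$ near $0$. For $R\geq1$ put
\[ h_R(\nu)=\int_\fa\check h(Z)b(Z/R)e^{i\nu(Z)}\,dZ. \]
For real $\nu$ we have
\begin{equation}\label{truncation}
h_R(\nu)-h(\nu)\ll_AR^{-A}(1+|\nu|)^{-A}.
\end{equation}
By the Paley-Wiener theorem, $h_R(\nu/t)$ is the transform of a function supported in the ball of radius $R/t$. Define $k_t$ by $\widehat k_t(\nu)=h_t(\nu/t)$.

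The function $\widehat k_t$ is the convolution of $h(\cdot/t)$ with a constant multiple of the Fourier transform of $b$. The latter decays rapidly in the tube $|\im\nu|\leq|\rho|$, which proves (1).

For $|Z|\leq2$, statement (2) follows from \eqref{inversion} and \eqref{plancherel}. For $|Z|>t$ the left-hand side vanishes. In the remaining range take $R=|Z|/2$. The function with transform $h_R(\nu/t)$ vanishes at $\exp(Z/t)$, so by \eqref{truncation}
\[ |k_t(\exp(Z/t))|\leq\int_{\fa^*}|h_t(\nu/t)-h_R(\nu/t)|\,\beta(\nu)\,d\nu\ll_At^NR^{-A}. \]

Finally, we have
\[ t^{-N}k_t(\exp(Z/t))=\int_{\fa^*}h_t(\nu)\,\varphi_{-t\nu}(\exp(Z/t))\,\frac{\beta(t\nu)}{t^{N-r}}\,d\nu. \]
By \eqref{iwasawa}, \eqref{plancherel} and dominated convergence, this tends to a positive multiple of
\[ \int_\fa\int_{K_\infty}h(\nu)e^{-i\langle\nu,\Ad_kZ\rangle}\prod_{\alpha>0}|\langle\alpha,\nu\rangle|^{m_\alpha}\,dk\,d\nu. \]
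Up to a positive constant, this is the integral in (3) written in polar coordinates.
\end{proof}

\subsection{Correlation of two periods}

\begin{proposition}\label{mixed}
Let $\bH_1$ and $\bH_2$ be adapted, with $\fp_{\bH_1}\subset\fp_{\bH_2}$. Let $h\geq0$ and $k_t$ be as in Lemma~\ref{kernel}, and assume that $h$ is not identically zero on $\fp_{\bH_2}^\perp$. There exists $c>0$ such that
\[ \sum_j\widehat k_t(\nu_j)\Per_{\bH_1}(f_j)\overline{\Per_{\bH_2}(f_j)}\sim c\,t^{N-d_{\bH_2}}\qquad(t\to\infty). \]
\end{proposition}

\begin{proof}
Write $Y=Y_{\bH_2}$ and $d=d_{\bH_2}$. By \eqref{spectral}, the sum is the integral of $\mathcal K_{\bH_2}[k_t]$ over $[\bH_1]$. In view of \eqref{geometric} we consider
\[ I_t(z,\gamma)=t^{d-N}\int_{\gamma Y}k_t(z,y)\,dy\qquad(z\in S). \]
Let $z_0\in\gamma Y$ be the point nearest to $z$. Then $\operatorname{dist}(z_0,y)\leq2\operatorname{dist}(z,y)$ for $y\in\gamma Y$, so Lemma~\ref{kernel}(2) shows that $I_t(z,\gamma)$ is uniformly bounded. It also shows that $I_t(z,\gamma)\to0$ if $z\notin\gamma Y$.

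If $z\in\gamma Y$, then $I_t(z,\gamma)=I_t(o,1)$, because $\bH_2(\R)$ is transitive on $Y$. Substitute $y=\exp(Z/t)o$ with $Z\in\fp_{\bH_2}$. Parts (2) and (3) of Lemma~\ref{kernel} and Fourier inversion give
\[ \lim_{t\to\infty}I_t(o,1)=c'\int_{\fp_{\bH_2}^\perp}h=:I>0. \]

Thus $t^{d-N}\mathcal K_{\bH_2}[k_t](x)$ converges boundedly to $I\cdot n(x)$, where $n(x)\geq0$ is the number of cosets $\gamma$ with $\epsilon(x,\gamma)=1$ and $x_\infty o\in\gamma Y$. Since $Y_{\bH_1}\subset Y$, the identity coset shows that $n(x)\geq1$ on the open subgroup $\bH_1(\R)(K_f\cap\bH_1(\A_f))$ of $\bH_1(\A)$. The proposition follows by dominated convergence, with $c=I\int_{[\bH_1]}n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
The set $\Ad(K_\infty)\Omega$ is open in $\fp$. Choose a $K_\infty$-invariant $h\geq0$ with compact support in it, and not identically zero on $(\fp_\bH+\fp_\bL)^\perp$. Apply Proposition~\ref{mixed} to $\bH$ and $\bL$ in the appropriate order.

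If $\re\nu_j\notin t\Omega$, its distance to $t\supp h|_\fa$ is $\gg t+|\nu_j|$. By Lemma~\ref{kernel}(1) and Lemma~\ref{upper}, such terms contribute $o(1)$. The other terms have $\widehat k_t(\nu_j)\ll1$. Hence
\[ t^e\ll\sum_{\re\nu_j\in t\Omega}|\Per_\bH(f_j)||\Per_\bL(f_j)|. \]
Only the indices with $\Per_\bL(f_j)\neq0$ contribute. The theorem follows from the Cauchy-Schwarz inequality and Lemma~\ref{upper} for $\bL$.
\end{proof}

\subsection{Bounded windows}

\begin{proposition}\label{localmean}
Let $G$ be $\operatorname{PGL}_n(\C)$ with $n\geq3$ or $\operatorname{PGL}_n(\R)$ with $n\geq4$, and let $\fp_\bH=\fa$. Let $\Omega$ be a compact set of regular elements. For $t\geq2$ and $\mu\in t\Omega$ we have $\mathcal M_\bH(\mu)\ll t^{-r}$, with an additional factor $(\log t)^3$ if $G=\operatorname{PGL}_4(\R)$.
\end{proposition}

\begin{proof}
By \eqref{spectral} and Lemma~\ref{window}, the sum in \eqref{defM} is at most $\|\mathcal K_\bH[k'_\mu]\|_2^2$. Choose $b\in C_c(\bH(\A))$ whose $\bH(\Q)$-translates sum to $1$. Then $\mathcal K_\bH[k'_\mu]$ is the sum of the $\bG(\Q)$-translates of
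\[ \Psi(x)=\int_{\bH(\A)}b(h)k'_\mu(x^{-1}h)\,dh, \]
which is supported in a fixed compact set. Therefore
\[ \|\mathcal K_\bH[k'_\mu]\|_2^2\ll\int_{\bG(\A)}|\Psi|^2\ll\int_\fa|k_\mu(\exp Z)|\,dZ. \]

Let $z_1,\ldots,z_n$ be the diagonal entries of $Z$, and put $y_{il}=(1+t|z_i-z_l|)^{-1}$. All roots have the same multiplicity $m_\alpha\in\{1,2\}$. By \eqref{inversion}, Lemma~\ref{window}(2) and \eqref{Marbound},
\[ k_\mu(\exp Z)\ll\tb(\mu)\prod_{i<l}y_{il}^{m_\alpha/2}. \]
Two given indices are adjacent in a proportion $2/n$ of the orderings of $\{1,\ldots,n\}$. With $s=nm_\alpha/4$, the inequality of arithmetic and geometric means gives
\[ \prod_{i<l}y_{il}^{m_\alpha/2}\leq\frac1{n!}\sum_{w\in W}\prod_{i=1}^ry_{w(i),w(i+1)}^s. \]
Each term on the right has integral $\ll\bigl(\int_0^1(1+tz)^{-s}dz\bigr)^r$ over the unit ball. We have $s>1$ except for $\operatorname{PGL}_4(\R)$, where $s=1$.
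\end{proof}

\section{Counting distinguished forms}\label{counting}

\subsection{Transfer to the general linear group}

\begin{lemma}\label{JL}
Let $D$ be a central division algebra of degree $n$ over a number field $F$, split at infinity, and let $\bG=\Res_{F/\Q}\mathbf{PGL}_1(D)$. Every $f_j$ generates an irreducible representation $\pi$, and each $\pi$ arises from $O(1)$ indices $j$. If $\re\nu_j$ is regular, there is a cuspidal representation $\Pi$ of $\operatorname{GL}_n(\A_F)$ that agrees with $\pi$ at all places where $D$ splits. It determines $\pi$, and its conductor is bounded independently of $j$.
\end{lemma}

\begin{proof}
By \cite[Theorem 5.1]{Bad}, multiplicity one and strong multiplicity one hold for $D^\times$. This gives the irreducibility. The dimension of $\pi^{K_\infty K_f}$ is bounded by Bernstein's uniform admissibility theorem \cite{Ber}.

The same theorem of \cite{Bad} gives an injection $\pi\mapsto\Pi$ into the discrete spectrum of $\operatorname{GL}_n(\A_F)$, with $\pi_v=\pm\mathbf{LJ}(\Pi_v)$ at every place. Here $\mathbf{LJ}$ is the local Jacquet-Langlands map on Grothendieck groups, which commutes with parabolic induction. If $\Pi$ is not cuspidal, then by \cite{MW} it is a constituent of a representation induced from at least two twists of one cuspidal representation by real powers of $|\det|$. Two coordinates of $\re\nu_j$ then coincide. So $\Pi$ is cuspidal when $\re\nu_j$ is regular.

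It remains to bound the conductor at the finitely many bad places $v$. Being generic, $\Pi_v$ is induced from essentially square-integrable representations $\delta_1,\ldots,\delta_k$. Hence $\pi_v$ is induced from their Jacquet-Langlands transfers $\delta_i'$. Because $\pi_v$ has a nonzero vector invariant under a fixed principal congruence subgroup, so does each $\delta'_i$. Up to unramified twist there are only finitely many such $\delta_i'$ \cite[Th\'eor\`eme VIII.1.2]{Wal}, and therefore only finitely many possible $\delta_i$.
\end{proof}

\subsection{Unitary periods}\label{unitarysec}

Let $F$, $D$ and $\bG$ be as in Theorem~\ref{simplified}, and let $\tau$ be an involution of the second kind on $D$. Let $\bL$ be the identity component of the fixed group of $g\mapsto\tau(g)^{-1}$ in $\bG$.

\begin{proposition}\label{countunitary}
The number of $j$ with $\nu_j$ real and regular, $|\nu_j|\leq t$ and $\Per_\bL(f_j)\neq0$ is $O(t^{n(n+1)/2-1})$.
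\end{proposition}

\begin{proof}
Let $\pi$ and $\Pi$ be as in Lemma~\ref{JL}. We first show that $\Pi$ is Galois invariant, by an argument that goes back to \cite{HLR}. Each $\pi_p$ carries a nonzero $\bL(\Q_p)$-invariant functional. Let $p=v\bar v$ be a good prime that splits in $F$. We may identify $D\otimes\Q_p$ with $M_n(\Q_p)^2$ in such a way that $\tau(x,y)=({}^ty,{}^tx)$. Then $\bL(\Q_p)$ consists of the pairs $(g,{}^tg^{-1})$. Since $g\mapsto{}^tg^{-1}$ takes an irreducible representation to its contragredient, the existence of the functional implies that $\Pi_v\cong\Pi_{\bar v}$. At a good inert prime, $\Pi_v$ is unramified and hence Galois invariant. So $\Pi$ is Galois invariant by strong multiplicity one.

By \cite[Chapter 3, Theorems 4.2 and 5.1]{AC}, there is a cuspidal representation $\pi_0$ of $\operatorname{GL}_n(\A)$ whose base change is $\Pi$ at every place. Its central character is trivial or is the quadratic character of $F$. Local base change corresponds to restriction of Langlands parameters; see \cite[Lemma VII.2.6]{HT} for the finite places. The parameter of $\pi_{0,p}$ is therefore a direct summand of the parameter induced from that of $\Pi_v$, for $v\mid p$. By the formula for the conductor of an induced representation, $\pi_0$ has bounded conductor.

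At infinity, the parameter of $\Pi$ is a sum of characters $z\mapsto(z\bar z)^{s_i}$ with $s_i\ll t$. The parameter of $\pi_{0,\infty}$ is thus trivial on the unit circle, which is the commutator subgroup of the Weil group of $\R$. It is consequently a sum of characters $\operatorname{sgn}^{e_i}|\cdot|^{s_i}$. Being generic, $\pi_{0,\infty}$ is the corresponding principal series. It contains one of the $\operatorname O(n)$-types $\bigwedge^k\C^n$, and its Casimir eigenvalue is $O(t^2)$.

Each $\pi_0$ therefore contributes a cusp form of eigenvalue $O(t^2)$ with values in one of finitely many homogeneous vector bundles, over a fixed finite union of congruence quotients of $\operatorname{SL}_n(\R)/\operatorname{SO}(n)$. Distinct $\pi_0$ give orthogonal forms. This symmetric space has dimension $n(n+1)/2-1$, so the upper bound in Weyl's law for cusp forms \cite{Do1,Mul} gives the result.
\end{proof}

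\subsection{Linear periods}\label{linearsec}

Let $D$ and $\bG$ be as in Theorem~\ref{real}. Let $B\subset D$ be the centralizer of a quadratic subfield, and let $\bL$ be the image of $B^\times$ in $\bG$.

\begin{proposition}\label{countlinear}
The number of $j$ with $\nu_j$ real and regular, $|\nu_j|\leq t$ and $\Per_\bL(f_j)\neq0$ is $O(t^{m^2+m})$.
\end{proposition}

\begin{proof}
Let $\Pi$ be as in Lemma~\ref{JL}. For almost all $p$, the representation $\Pi_p$ of $\operatorname{GL}_{2m}(\Q_p)$ has a nonzero functional that is invariant either under $\operatorname{GL}_m(\Q_p)^2$ or under $\operatorname{GL}_m$ of a quadratic extension of $\Q_p$. An irreducible representation with such a functional is self-dual, by \cite{JR} in the first case and by \cite{Guo,BrM} in the second. Hence $\Pi$ is self-dual.

Moreover, $\Pi$ is spherical at infinity and has bounded conductor. Kala \cite[Theorem 1.1]{Kal} has shown that the number of self-dual cuspidal representations of $\operatorname{GL}_{2m}(\A)$ that have a nonzero vector invariant under $\operatorname O(2m)$ and under a given principal congruence subgroup, and that have Laplacian eigenvalue at most $\lambda$, is $O(\lambda^{(m^2+m)/2})$. The result follows.
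\end{proof}

\subsection{Orthogonal periods}\label{orthsec}

Let $F$, $V$ and $\bG$ be as in Theorem~\ref{orthogonal}. Let $q$ be the quadratic form and $v_0$ the place where it is indefinite. Following \cite{RS,Do2}, we use the theta lift to the metaplectic cover of $\mathbf{SL}_2$. We need a bound for the number of cusp forms when only one of the archimedean parameters is large.

\begin{lemma}\label{hilbert}
Fix a congruence level, a half-integral weight $(\kappa_v)_v$ and a constant $c>0$. Let $\mathcal S(t)$ be the span of the Hilbert-Maass cusp forms over $F$ of this level and weight whose Laplacian eigenvalue is at most $ct^2$ at $v_0$ and at most $c$ at the other real places. Then $\dim\mathcal S(t)\ll t^2$ for $t\geq1$.
\end{lemma}

\begin{proof}
We may assume that the level is a torsion-free principal congruence subgroup. Put $\ell=[F:\Q]$, $t_{v_0}=t$, and $t_v=1$ for $v\neq v_0$. Multiply distances in the $v$th upper half-plane by $t_v$. The Hilbert modular variety becomes a manifold of volume $\asymp t^2$, and the forms are sections of a Hermitian line bundle with connection. The curvatures of the manifold and of the bundle are bounded independently of $t$. The eigenvalue conditions give
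\begin{equation}\label{energy}
\|\nabla\phi\|_2\ll\|\phi\|_2\qquad(\phi\in\mathcal S(t)).
\end{equation}

At a cusp, with coordinates $x_v+iy_v$, the form $\phi$ has a Fourier expansion over the nonzero elements $\xi$ of a fixed fractional ideal. The covariant derivative along the unit vector in the direction $x_v$ multiplies the $\xi$th term by $it_v^{-1}(2\pi\xi_vy_v-\kappa_v/2)$. In the region $\prod y_v>Rt$ we have $\prod t_v^{-1}|\xi_v|y_v\gg R$. For large $R$, one of these multipliers therefore has size $\gg R^{1/\ell}$. By Parseval's identity and \eqref{energy}, we may fix $R$ so that these regions together carry at most half of the $L^2$-mass of any $\phi\in\mathcal S(t)$.

On their complement the injectivity radius is bounded below independently of $t$. Indeed, only the translations $x\mapsto x+b$ at a cusp need to be considered, and for these $\prod t_v|b_v|/y_v\gg1/R$. For small $\varepsilon$, cover the complement by $O(\varepsilon^{-2\ell}t^2)$ balls of radius $\varepsilon$, with overlap bounded independently of $\varepsilon$. Trivialize the bundle on each ball by radial parallel transport. If $\phi$ has mean zero on every ball, the Poincar\'e inequality gives
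\[ \tfrac12\|\phi\|_2^2\ll\varepsilon^2\bigl(\|\nabla\phi\|_2^2+\|\phi\|_2^2\bigr). \]
By \eqref{energy} this forces $\phi=0$ when $\varepsilon$ is a sufficiently small constant. So $\dim\mathcal S(t)$ is at most the number of balls.
\end{proof}

The group $K_\infty$ is the stabilizer of an orthogonal decomposition of $V\otimes_\Q\R$ into a positive and a negative subspace. Let $q^+$ be the corresponding positive definite majorant. Let $w\in V$ be a nonzero vector in the positive subspace, and $\bL\subset\bG$ its stabilizer.

\begin{proposition}\label{countorthogonal}
After enlarging the set of bad primes, there is an orthonormal basis of Hecke-Maass forms for which the number of $j$ with $\lambda_j\leq t^2$ and $\Per_\bL(f_j)\neq0$ is $O(t^2)$ for $t\geq1$.
\end{proposition}

\begin{proof}
By Witt's theorem, the quadric $q=q(w)$ is a single orbit of $\mathbf{SO}(V)$ over $F$ and over $\A_F$. The set $K_fw$ is compact and open in its finite adelic points. Choose a $K_f$-stable compact open subset of $V\otimes\A_f$ that meets the quadric exactly in $K_fw$. Let $\Phi$ be the product of its characteristic function with the Gaussian $e^{-2\pi q^+}$. Add to the bad primes those at which these data are ramified. With $\omega_\psi$ denoting the Weil representation, put
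\[ \Theta f(g')=\int_{[\bG]}f(g)\sum_{x\in V}(\omega_\psi(g')\Phi)(g^{-1}x)\,dg \]
for $g'$ in the metaplectic cover of $\operatorname{SL}_2(\A_F)$.

Let $f$ be a Hecke-Maass form with eigenvalue $0<\lambda\leq t^2$. Then $\Theta f$ has fixed level and weight. Since $V$ is anisotropic, its constant term comes from $x=0$ alone, and it vanishes because $\int f=0$. At each real place, the Casimir elements of the two groups act on the Weil representation by operators that agree up to an affine transformation. Hence $\Theta f\in\mathcal S(t)$ for a suitable $c$.

More generally, let $z$ be a Hecke operator at a good prime or an element of the center of $U(\fg)$. There is an operator $z'$ of the same kind on the metaplectic group with $\Theta(zf)=z'\Theta f$ for all $f$; see \cite{How}, \cite[Chapter 5]{MVW} and \cite{Prz}. For orthogonal groups, the center of $U(\fg)$ gives all invariant differential operators on $S$. Nonzero lifts of forms in distinct joint eigenspaces are therefore linearly independent.

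We claim that $\Theta f\neq0$ if $\Per_\bL(f)\neq0$. Up to a positive factor, the Fourier coefficient of index $q(w)$ at the point $(iy,\ldots,iy)$ is
\[ \int_{\bL(\R)\backslash G}e^{-2\pi yq^+(g^{-1}w)}\int_{[\bL]}f(hg)\,dh\,dg. \]
On the real quadric, $q^+$ attains its minimum exactly on $K_\infty w$. As $y\to\infty$, the probability measure proportional to $e^{-2\pi yq^+(g^{-1}w)}dg$ therefore concentrates on $\bL(\R)K_\infty$. The inner integral is bounded and continuous in $g$, and equals $\Per_\bL(f)$ on that set. So the coefficient is nonzero for large $y$.

It follows that $\Per_\bL$ is nonzero on at most $\dim\mathcal S(t)+O(1)\ll t^2$ joint eigenspaces with $\lambda\leq t^2$. In every joint eigenspace, choose an orthonormal basis in which at most one vector has nonzero $\bL$-period.
\end{proof}

\section{Extreme values of toric periods}\label{extreme}

In this section we prove Theorems~\ref{simplified}--\ref{orthogonal}. By \S\ref{periods}, we are free to choose any Cartan involution for which the torus is adapted.

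\subsection{CM tori}

\begin{lemma}\label{involution}
Let $D$ be as in Theorem~\ref{simplified} and let $E\subset D$ be a maximal subfield that is CM. There are an involution $\tau$ of the second kind on $D$ and an isomorphism $D\otimes_\Q\R\cong M_n(\C)$ under which $\tau$ is the conjugate transpose and $E\otimes_\Q\R$ is the diagonal algebra.
\end{lemma}

\begin{proof}
An involution of a simple subalgebra extends to $D$ provided that it agrees on $F$ with some involution of $D$ \cite[Theorem 4.14]{KMRT}. So complex conjugation on $E$ extends to an involution $\tau_1$ of the second kind. Choose an isomorphism $D\otimes\R\cong M_n(\C)$ that makes $E$ diagonal. Then $\tau_1(x)=b^{-1}\,{}^t\bar x\,b$ for a Hermitian matrix $b$. Since $\tau_1$ acts on the diagonal matrices by complex conjugation, $b$ is diagonal and real.

By weak approximation, the maximal totally real subfield of $E$ contains an element $c$ whose diagonal entries have the same signs as those of $b$. As $\tau_1(c)=c$, the map $\tau(x)=c\tau_1(x)c^{-1}$ is again an involution. It is given by the positive diagonal matrix $bc^{-1}$. Conjugating the isomorphism by the square root of this matrix gives the statement.
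\end{proof}

\begin{proof}[Proof of Theorems~\ref{complex} and \ref{simplified}]
We may shrink $\Omega$ so that its closure is compact and regular. Take $\tau$ as in Lemma~\ref{involution}, let $\theta(g)=\tau(g)^{-1}$, and let $\bL$ be as in \S\ref{unitarysec}. Then $\fp$ is the space of Hermitian matrices of trace zero, and $N=n^2-1$. Both subgroups are adapted, with $\fp_\bL=0$ and with $\fp_\bH=\fa$ the diagonal subspace.

Conjugating an element of $\fa$ by the unitary matrix $(n^{-1/2}e^{2\pi ikl/n})_{k,l}$ gives a matrix with zero diagonal. So every element of $\fa$ is $K_\infty$-conjugate to a vector orthogonal to $\fa$. Theorem~\ref{transfer} therefore applies with $e=N-r$, and gives
\[ \sum_{\substack{\nu_j\in t\Omega\\ \Per_\bL(f_j)\neq0}}|\Per_\bH(f_j)|^2\gg t^{N-2r}. \]
By Proposition~\ref{countunitary} the sum has $O(t^{n(n+1)/2-1})$ terms. One of them must satisfy
\[ |\Per_\bH(f_j)|^2\gg t^{n(n-1)/2-2r}=t^{-r}\,t^{(n-1)(n-2)/2}. \]
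We have $\mathcal M_\bH(\nu_j)\asymp t^{-r}$ by \eqref{defM} and Proposition~\ref{localmean}, and this proves Theorem~\ref{complex}. Since $\lambda_j\asymp t^2$, Theorem~\ref{simplified} follows.
\end{proof}

\subsection{Tori with a quadratic subfield}

\begin{proof}[Proof of Theorem~\ref{real}]
Shrink $\Omega$ around the given point so that its closure is compact and regular. Let $\bL$ be as in \S\ref{linearsec}, for a quadratic field contained in the given maximal subfield. Choose an isomorphism $D\otimes\R\cong M_n(\R)$ under which $\bH(\R)$ is diagonal and $\bL(\R)$ is block diagonal with two blocks of size $m$. Both groups are adapted for $\theta(g)={}^tg^{-1}$, and $\fp_\bH\subset\fp_\bL$.

The space $\fp_\bL^\perp$ consists of the matrices $\left(\begin{smallmatrix}0&Z\\{}^tZ&0\end{smallmatrix}\right)$ with $Z\in M_m(\R)$. It has dimension $m^2$. For $Z=\operatorname{diag}(x_1,\ldots,x_m)$, the eigenvalues of this matrix are the $\pm x_i$. Theorem~\ref{transfer} therefore applies, and bounds its sum from below by $t^{m^2}$. By Proposition~\ref{countlinear}, some $j$ with $\nu_j\in t\Omega$ has
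\[ |\Per_\bH(f_j)|^2\gg t^{-m}=t^{-r}\,t^{m-1}. \]
The statement about $\mathcal R_\bH$ follows from Proposition~\ref{localmean}.
\end{proof}

\subsection{Odd orthogonal groups}

\begin{proof}[Proof of Theorem~\ref{orthogonal}]
The torus $\bH$ is the restriction of scalars of a maximal torus of $\mathbf{SO}(V)$. Since $\dim V$ is odd, the zero weight space of this torus is a nondegenerate line $Fw$. Let $\bL\supset\bH$ be the stabilizer of $w$. It has $\R$-rank $r$, so $q(w)$ is positive at $v_0$ and $w^\perp$ has signature $(s-1,r)$ there.

The Cartan involution is conjugation by the map that is $1$ on the positive subspace and $-1$ on the negative subspace. This map normalizes the torus, so it preserves the line spanned by $w$ at $v_0$. Thus $w$ lies in the positive subspace, and $\bL$ is adapted. We have $N-d_\bL=sr-(s-1)r=r$.

Apply Theorem~\ref{transfer} to the basis from Proposition~\ref{countorthogonal}, with $\Omega=\{1<|\nu|<2\}$. The sum is $\gg t^r$ and has $O(t^2)$ terms. So some $f_j$ with $\lambda_j\asymp t^2$ has $|\Per_\bH(f_j)|^2\gg t^{r-2}$, which is the assertion.
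\end{proof}

\section{Comparison of trace formulas}\label{comparison}

From now on $\bG$ and $\bH$ are as in Theorem~\ref{resonance}, and $d=d_\bH$. Let $\fg^{(i)}$ be the real Lie algebras of the $\Q$-simple factors of $\bG$, and put $|\mu|_{\min}=\min_i|\mu^{(i)}|$. We have
\begin{equation}\label{proper}
\fp\cap\fg^{(i)}\not\subset\fp_\bH\qquad\text{for all }i.
\end{equation}
Indeed, $\fp\cap\fg^{(i)}$ generates a nonzero ideal of $\fg$ as a Lie algebra, and the largest ideal of $\fg$ contained in the Lie algebra of $\bH$ is defined over $\Q$. In particular $d<N$.

Fix a $K_f$-stable lattice in the rational Lie algebra of $\bG$. For $g\in\bG(\A_f)$, let $\den(g)$ be the least common denominator of $\Ad_g$ and $\Ad_g^{-1}$ with respect to this lattice. Let $\mathcal H_M\subset\mathcal H$ consist of the functions supported on $\den\leq M$.

\subsection{The trace formula}

The following is a version of the upper bound in \cite[Theorem 3.1]{BM1}. We give a proof because our hypotheses on $\bG$ are weaker.

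\begin{lemma}\label{trace}
There exist $A,\eta>0$ such that for all $M\geq1$, $\omega\in\mathcal H_M$ and $\mu\in\fa^*$,
\[ \sum_{|\re\nu_j-\mu|\leq1}|\widehat\omega(f_j)|^2\ll\tb(\mu)\|\omega\|_2^2\bigl(1+M^A(1+|\mu|_{\min})^{-\eta}\bigr). \]
\end{lemma}

\begin{proof}
In this proof $A$ and $\eta$ may change from line to line. By Lemma~\ref{window}, the sum is at most
\[ \int_{[\bG]}\sum_{\gamma\in\bG(\Q)}\bigl(k_\mu\otimes(\omega*\omega^*)\bigr)(x^{-1}\gamma x)\,dx. \]
We have $|\omega*\omega^*|\leq\|\omega\|_2^2$, and we may let $x$ range over a fixed compact set. The contributing $\gamma$ are then bounded in $G$ and have $\den(\gamma)\ll M^2$. There are $O(M^A)$ of them. By \eqref{inversion}, \eqref{BPbound} and Lemma~\ref{window}(2),
\begin{equation}\label{kmubound}
k_\mu(\exp Z)\ll\tb(\mu)(1+|\mu_\fs||Z_\fs|)^{-1/2}
\end{equation}
for every noncompact simple ideal $\fs$. The central elements therefore contribute $O(\tb(\mu)\|\omega\|_2^2)$.

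Let $\gamma$ be noncentral. Then $\Ad_\gamma$ is nontrivial on some $\fg^{(i)}$, and by Galois conjugation it is nontrivial on every simple ideal of $\fg^{(i)}$. Choose a noncompact one, $\fs$, with $|\mu_\fs|\gg|\mu|_{\min}$. This ideal is defined over a number field, so Liouville's inequality gives $\|\Ad_\gamma|_\fs-1\|\gg M^{-A}$.

Using the Hilbert-Schmidt norm attached to $\theta$, define a function on $S$ by
\[ \Delta_\gamma(xo)=\|\Ad_{x^{-1}\gamma x}|_\fs\|^2-\dim\fs. \]
If $x^{-1}\gamma x\in K_\infty\exp(Z)K_\infty$ with $Z$ bounded, then $\Delta_\gamma(xo)\asymp|Z_\fs|^2$. The function $\Delta_\gamma$ lies in a fixed finite-dimensional space of real analytic functions on $S$, on which we fix a norm, and it depends polynomially on $\Ad_\gamma|_\fs$. It vanishes identically only if $\Ad_\gamma|_\fs$ commutes with every Cartan involution of $\fs$, that is, only if $\Ad_\gamma|_\fs=1$. By \L ojasiewicz's inequality, $\|\Delta_\gamma\|\gg M^{-A}$.

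By compactness, a function of norm $1$ in this space has, at each point of a fixed compact set, a derivative of bounded order that is bounded away from zero. The van der Corput estimate for sublevel sets then shows that the set where $\Delta_\gamma\leq\varepsilon$ has volume $O((\varepsilon M^A)^\eta)$ in that compact set. Take $\varepsilon=(1+|\mu_\fs|)^{-1}$ and use \eqref{kmubound}. The integral of $|k_\mu(x^{-1}\gamma x)|$ is then $\ll\tb(\mu)M^A(1+|\mu|_{\min})^{-\eta}$. Summing over $\gamma$ completes the proof.
\end{proof}

\subsection{The relative trace formula}

We use test functions for which both sides of the relative trace formula are nonnegative, as is done for the zeta function in \cite{BS}. No bounds for relative orbital integrals are then required. For nonzero $\omega\in\mathcal H$ with nonnegative values, put
\[ Q(\omega)=\frac1{\|\omega\|_2^2}\int_{\bH(\A_f)}\omega*\omega^*\geq1. \]

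\begin{proposition}\label{quotient}
There exists $\delta>0$ such that for all large $t$ and all nonzero $\omega\in\mathcal H_{t^\delta}$ with nonnegative values,
\[ \max_{|\re\nu_j|\leq t^2}\mathcal R_\bH(f_j)\gg Q(\omega). \]
\end{proposition}

\begin{proof}
Fix a nonnegative $u\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$, and define $u_t(\exp Z)=t^Nu(t|Z|)$. The $l$th power of the Laplacian applied to $u_t$ has $L^1$-norm $O_l(t^{2l})$. Hence $\widehat u_t(\nu_j)\ll_l(1+|\nu_j|/t)^{-l}$ for every $l$. Put
\[ \Sigma=\sum_j|\widehat u_t(\nu_j)|^2\,|\widehat\omega(f_j)|^2\,|\Per_\bH(f_j)|^2. \]
This is the integral over $[\bH]^2$ of the automorphic kernel of the nonnegative function $(u_t*u_t)\otimes(\omega*\omega^*)$. Keep only the terms $\gamma\in\bH(\Q)$ and unfold. Since $u_t*u_t\gg t^N$ on the ball of radius $1/2t$, we obtain
\begin{equation}\label{lower}
\Sigma\gg t^{N-d}\|\omega\|_2^2\,Q(\omega).
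\end{equation}

For the upper bound, tile $\fa^*$ by cubes $B$ of diameter $1$. Let $\mu_B$ be the center of $B$, and put $m(B)=\tb(\mu_B)\sup_B\mathcal M_\bH$. We claim that for $1\leq U\leq T$,
\begin{equation}\label{cubes}
\sum_{|\mu_B|\leq T}m(B)\ll T^{N-d},\qquad
\sum_{\substack{|\mu_B|\leq T\\|\mu_B|_{\min}\leq U}}m(B)\ll T^{N-d}(U/T)^{1/2}.
\end{equation}
For the second term of $\mathcal M_\bH$ this follows from Lemma~\ref{upper} and \eqref{proper}. For the first term, the cubes with $1+|\mu_B|\asymp T'$ contribute $O(T'^{\,N-d})$ to the first sum and $O(T'^{\,N-d}\min(1,U/T'))$ to the second. Summing over dyadic $T'$ proves the claim, because $N-d\geq1$.

Let $R$ be the maximum in the statement. By the decay of $\widehat u_t$ and Lemmas~\ref{upper} and \ref{trace}, the terms with $|\re\nu_j|>t^2$ contribute $O(\|\omega\|_2^2)$ to $\Sigma$. For the other terms we use $|\Per_\bH(f_j)|^2\leq R\,\mathcal M_\bH(\re\nu_j)$ and apply Lemma~\ref{trace} in each cube. They contribute
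\[ \ll R\|\omega\|_2^2\sum_B(1+|\mu_B|/t)^{-N-1}m(B)\bigl(1+t^{\delta A}(1+|\mu_B|_{\min})^{-\eta}\bigr). \]
Choose $\delta$ with $\delta A\leq\min(\eta/2,1/4)$. The last factor is bounded when $|\mu_B|_{\min}>t^{1/2}$, and is $O(t^{1/4})$ in general. By \eqref{cubes} with $U=t^{1/2}$, the sum over $B$ is $O(t^{N-d})$. Thus $\Sigma\ll(Rt^{N-d}+1)\|\omega\|_2^2$, and comparison with \eqref{lower} finishes the proof.
\end{proof}

\section{Construction of amplifiers}\label{amplifiers}

It remains to make $Q(\omega)$ large. The local operators are those of \cite{BM1}, and the coefficients are modeled on \cite{Sou,Mil1,Mic2}.

\subsection{Preliminary computations}

Let $\sigma\in\{0,\frac12,1\}$, and assume that $\sigma(\bG,\bH)\leq\sigma$. Choose a cocharacter $\chi\neq1$ with $\|\chi\|_\bG-2\|\chi\|_\bH\leq\sigma$. Choose a maximal torus of $\bH_{\overline\Q}$ that contains its image, and a maximal torus of $\bG_{\overline\Q}$ that contains the first. Both are defined and split over some finite Galois extension of $\Q$. Let $\mathcal P$ be the set of sufficiently large primes that split completely in this extension. It has positive density by Chebotarev's theorem.

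For $p\in\mathcal P$ we regard $\chi(p)$ as an element of $\bH(\Q_p)$. The groups $K_p$ and $K_{\bH,p}=K_p\cap\bH(\Q_p)$ fix hyperspecial points in the apartments of the two tori. By \cite[Proposition 7.4]{Gro},
\[ \Vol_\bG(K_p\chi(p)^{\pm1}K_p)\asymp p^{2\|\chi\|_\bG},\qquad
\Vol_\bH(K_{\bH,p}\chi(p)K_{\bH,p})\asymp p^{2\|\chi\|_\bH}. \]
Let $\tau_p$ be the characteristic function of $K_p\chi(p)K_p\cup K_p\chi(p)^{-1}K_p$, scaled to have $L^2$-norm $1$. It is self-adjoint and vanishes on $K_p$. For some constant $c_0\in(0,1]$ we have
\[ \int_{\bH(\Q_p)}\tau_p\geq a_p:=c_0p^{-\sigma},\qquad
\int_{\bH(\Q_p)}\tau_p*\tau_p\geq(\tau_p*\tau_p)(1)=1. \]

From now on $l$ and $l'$ denote squarefree products of primes in $\mathcal P$, and $\tau_l$ denotes the product of the $\tau_p$ with $p\mid l$. The $\tau_l$ are orthonormal, and $\tau_l\in\mathcal H_{l^b}$ for a fixed $b>0$. For $\omega=\sum_lx_l\tau_l$ with $x_l\geq0$, we therefore have
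\begin{equation}\label{gcd}
Q(\omega)\geq\Bigl(\sum_lx_l^2\Bigr)^{-1}\sum_{l,l'}x_lx_{l'}\prod_{p\,\mid\,ll'/(l,l')^2}a_p.
\end{equation}
Proposition~\ref{quotient} applies when $x_l$ is supported on $l\leq M:=t^{\delta/b}$.

\subsection{Lower bounds}

\begin{proof}[Proof of Theorem~\ref{resonance}]
Take $t$ to be a small multiple of $x^{1/4}$, so that the forms in Proposition~\ref{quotient} have $\lambda_j\leq x$. Below, $c$ denotes a positive constant.

If $\sigma=0$, take $\omega=\sum_{p\in\mathcal P,\,p\leq M}\tau_p$. Then \eqref{gcd} gives $Q(\omega)\gg M/\log M$.

If $\sigma=1$, take $x_l=1$ for the divisors $l$ of the product of the primes $p\in\mathcal P$ with $p\leq\frac12\log M$, and $x_l=0$ otherwise. This product is at most $M$ when $M$ is large. Then
\[ Q(\omega)\geq\prod_{\substack{p\in\mathcal P\\p\leq\frac12\log M}}(1+a_p)\gg(\log\log M)^c. \]

If $\sigma=\frac12$, put $y=\log M/(12\log\log M)$. For $p\in\mathcal P$ with $y<p\leq y^2$, put $x_p=\sqrt{y/p}$, so that $a_p\leq x_p\leq1$. All sums and products below run over these primes. For large $y$ we have $1\ll\sum1/p\leq1$. Extend $x_p$ multiplicatively to squarefree integers. Without any truncation, the double sum in \eqref{gcd} equals
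\[ Z=\prod_p(1+2a_px_p+x_p^2). \]
Its terms, divided by $Z$, form a probability distribution on pairs $(l,l')$. The expected number of primes dividing $ll'$ is at most
\[ \sum_p(2a_px_p+x_p^2)\leq3\sum_px_p^2\leq3y. \]
By Markov's inequality, the pairs for which this number is at most $6y$ contribute at least $Z/2$.

Now set $x_l=0$ when $l$ has more than $6y$ prime factors. The remaining $l$ satisfy $l\leq y^{12y}\leq M$, and \eqref{gcd} gives
\[ Q(\omega)\geq\frac12\prod_p\frac{1+2a_px_p+x_p^2}{1+x_p^2}\geq\frac12\prod_p\Bigl(1+\frac{c_0\sqrt y}p\Bigr)\gg e^{c\sqrt y}. \]

In each case, Proposition~\ref{quotient} gives the bound stated in the theorem.
\end{proof}

\end{document}
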